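\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\roman*.,leftmargin=8mm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\mb}{\mathbf}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\artanh}{artanh}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\LARGE\textbf{Instability of Hunter's collapsing stars}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We reduce the radial mode equation of a smooth self-similar collapsing solution of the Euler--Poisson system, with $p=\rho^\gamma$ and $1\le\gamma<4/3$, to a Schr\"odinger equation on the half line. From this we prove that the number of modes growing faster than the time translation mode equals the number $N$ of zeros of the velocity inside the sonic radius; that the solution is nonlinearly unstable when $N\ge1$; and that for $\gamma<6/5$ the number $N$ tends to infinity with the central density. For the Hunter solutions of large central density we show that there are no other unstable modes, and we find the limits of the growth rates. Instability of the Hunter solutions was previously known from numerical and formal computations.
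\end{abstract}

\section{Introduction}

The collapse of a gas cloud under its own weight is described in Newtonian physics by the \emph{Euler--Poisson system}
\begin{align}
\partial_t\rho+\nabla\cdot(\rho\mb u)&=0,\label{EP1}\\
\rho D_t\mb u+\nabla p+\rho\nabla\Phi&=0,\qquad\Delta\Phi=4\pi\rho.\label{EP2}
\end{align}
The density $\rho$, velocity $\mb u$, pressure $p$ and potential $\Phi$ depend on $t$ and $\mb x\in\R^3$, and $D_t=\partial_t+\mb u\cdot\nabla$. We take the \emph{polytropic} law $p=\rho^\gamma$ with $1\le\gamma<4/3$, which includes the isothermal gas $\gamma=1$. All solutions will be spherically symmetric. Thus $\mb u=u\,\mb x/r$ with $r=|\mb x|$, and $\partial_r\Phi=m/r^2$, where $m$ is the mass inside radius $r$. Throughout we write
\[n=2-\gamma,\qquad k=4-3\gamma.\]

A \emph{self-similar collapse} is a solution of the form
\begin{equation}\label{ansatz}
\rho=(-t)^{-2}\varrho(y),\qquad u=(-t)^{n-1}U(y),\qquad y=\frac r{(-t)^n},\qquad t<0.
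\end{equation}
Its central density becomes infinite at $t=0$. The speed of the gas relative to the spheres of constant $y$, and the speed of sound, are measured by
\[w=U+ny,\qquad c=(\gamma\varrho^{\gamma-1})^{1/2}.\]
The first point $y_*$ at which $w=c$ is the \emph{sonic point}. The region $y\le y_*$ is the backward sound cone of the singularity, and the stability of the collapse is decided there.

\subsection{History and background}

The first inhomogeneous isothermal collapse of this kind was computed by Larson \cite{Larson} and Penston \cite{Penston} in 1969. In 1977 Hunter \cite{Hunter} found a discrete family of further smooth solutions. Along this family the central density grows without bound and the velocity oscillates more and more often. Each member resembles a very dense static star near the centre. Hunter ended his paper by asking about the stability of these solutions; see \cite{Guide} for a recent account.

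The numerical answer came twenty years later, in work of Hanawa and Nakayama \cite{HN}, Brenner and Witelski \cite{BW}, and Maeda and Harada \cite{MH}. The Larson--Penston solution has no unstable radial mode, while the first few Hunter solutions have one, two, three and four. One therefore expects the $N$th Hunter solution to have exactly $N$. This count is behind the picture of gravitational collapse in which the Larson--Penston solution is the attractor and the first Hunter solution is the critical solution at the threshold of collapse \cite{MH,HMS}.

Rigorous results are recent. Guo, Had\v zi\'c and Jang \cite{GHJ} constructed the Larson--Penston solution. With Schrecker they constructed its analogue for $1<\gamma<4/3$ \cite{GHJS1}, and proved the nonlinear radial stability of the isothermal one by an argument that is partly computer assisted \cite{GHJS2}. Sandine constructed the Hunter solutions of large central density, for $\gamma=1$ in \cite{S1} and for $1<\gamma<6/5$ in \cite{S2}. To our knowledge none of the Hunter solutions has been proved to be unstable.

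Much more is known for static stars. Lam \cite{Lam} proved that liquid Lane--Emden stars of large central density have a growing mode when $\gamma<4/3$. For $\gamma<6/5$ his proof uses a planar dynamical system to compare the star with a singular power law solution, and then a test function on which a Hardy inequality fails. This scheme goes back to the work of Had\v zi\'c, Lin and Rein \cite{HLR} on relativistic stars. Mode counts for static stars are given by turning point principles \cite{HL,Lam2}, and nonlinear instability is proved in \cite{HM,LW}. These results depend on the self-adjointness of the linearised problem at a static star. On a collapsing background the eigenvalue problem is not self-adjoint.

\subsection{Main result and plan of the paper}

\begin{definition}\label{def profile}
A \emph{profile} is a pair $(\varrho,U)$ on an interval $[0,y_1]$ for which \eqref{ansatz} solves \eqref{EP1}--\eqref{EP2}, the functions $\varrho>0$ and $U/y$ are real analytic in $y^2$, and $w-c$ has exactly one zero $y_*$. We require $y_*<y_1$ and $\kappa:=(w-c)'(y_*)>0$. The \emph{index} $N$ of the profile is the number of zeros of $U$ in $(0,y_*)$.
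\end{definition}

The equations also have the static \emph{singular star}
\begin{equation}\label{singular}
\varrho_\infty(y)=\Big(\frac{\gamma k}{2\pi n^2}\Big)^{1/n}y^{-2/n},\qquad U_\infty=0,
\end{equation}
whose sonic point is the solution of $ny=c$.

\begin{definition}\label{def Hunter}
Let $\gamma<6/5$. A \emph{Hunter sequence} is a sequence of profiles along which $\varrho(0)\to\infty$, and $y_*$, $\varrho(y_*)$, $\varrho'(y_*)$ converge to their values for the singular star.
\end{definition}

This is the regime of \cite{Hunter,S1,S2}. So that nothing below depends on the details of those constructions, we show in the appendix that Hunter sequences exist for every $\gamma\in[1,6/5)$.

We call $\lambda\in\mathbb C$ an \emph{eigenvalue} if the linearisation of \eqref{EP1}--\eqref{EP2} at \eqref{ansatz} has a non-zero radial solution, or \emph{mode},
\[\delta\rho=(-t)^{-2-\lambda}\varrho_1(y),\qquad\delta u=(-t)^{n-1-\lambda}U_1(y),\]
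which is smooth on the closed ball $y\le y_*$. Shifting the time of collapse always produces the eigenvalue $\lambda=1$. Any other eigenvalue with $\Re\lambda\ge0$ is called \emph{unstable}. For $\gamma<6/5$ let
\[\nu=\big(7-5\gamma-\tfrac14\gamma^2\big)^{1/2},\qquad\vartheta(\lambda)=\Im\log\Gamma\big(\lambda-3+\tfrac52\gamma+i\nu\big)\quad(\lambda\in\R).\]
The function $\vartheta$ increases strictly to $+\infty$. For $l\ge1$ define $\Lambda_l>1$ by $\vartheta(\Lambda_l)=\vartheta(1)+l\pi$.

\begin{theorem}\label{main}
Let $1\le\gamma<4/3$.
\begin{enumerate}
\item A profile of index $N$ has exactly $N$ eigenvalues $\lambda\ne1$ with $\Re\lambda\ge1$. They are real, and each has one mode up to multiples.
\item If $\gamma<6/5$, every profile of large central density is linearly unstable. More precisely, as $\varrho(0)\to\infty$ we have $N\ge(1-o(1))\frac\nu{2\pi}\log\varrho(0)$, and the largest eigenvalue is at least a constant times $\varrho(0)^{1/2}$.
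\item All but finitely many members of a Hunter sequence have no eigenvalue with $0\le\Re\lambda<1$, and hence have exactly $N$ unstable modes. For each $l$, the $l$th smallest unstable eigenvalue converges to $\Lambda_l$.
\item Every profile with $N\ge1$ is nonlinearly unstable modulo the symmetries of the system, in the sense of Theorem \ref{nonlinear}.
\end{enumerate}
\end{theorem}

For $\gamma=1$ one finds $\Lambda_1\approx6.30$. Parts i and iv apply to a Hunter solution of any index, but we exclude the strip $0\le\Re\lambda<1$ only for large central density. Some hypothesis is needed there. The homogeneous isothermal collapse $\varrho=1/(6\pi)$, $U=-2y/3$ has index $0$, and yet $\chi=y^2-15$ solves its mode equation \eqref{mode} with $\lambda=1/3$.

The guiding idea is that of \cite{Lam}. The planar system of the static star is an invariant plane of the self-similar equations, so a dense profile follows the singular star over many scales, and on these scales the Hardy inequality fails. To turn this into growing modes we need a quadratic form. We find it by showing that, after a change of unknown which is singular at the sonic point, the Lagrangian mode equation depends on $\lambda$ only through $(\lambda-\lambda_0)^2$, where $\lambda_0=(7-5\gamma)/2\le1$. The use of such a reduction to count eigenvalues by the zeros of the time translation mode is due to Bizo\'n \cite{Bizon}, for wave maps on Minkowski space. Related spectral questions for self-similar solutions built on a concentrated steady state are treated for the heat equation in \cite{CRS}. Part iii also covers the region $\Re\lambda<\lambda_0$, where self-adjointness gives no information. Part iv uses the scheme of Grenier \cite{Grenier}.

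Section 2 describes the profiles. Section 3 proves parts i--iii, and Section 4 proves part iv.

\section{Self-similar profiles and their properties}

\subsection{Dynamical system formulation of the profile equation}

Let $M(y)=4\pi\int_0^y\varrho(\tilde y)\tilde y^2d\tilde y$. The equation $D_tm=0$ and the momentum equation become
\begin{equation}\label{profile ode}
wM'=kM,\qquad(1-n)U+wU'+c^2\frac{\varrho'}\varrho+\frac M{y^2}=0.
\end{equation}
In particular $w>0$ for $y>0$, $(\varrho y^2w)'=k\varrho y^2$, and $U'(0)=k/3-n=-2/3$. We introduce
\[\alpha=\frac{4\pi y^3\varrho}M=\frac{ky}w,\qquad\beta=\frac M{yc^2},\qquad z=\frac wc,\qquad\ell=-\frac{y\varrho'}\varrho.\]
The map $(y,\varrho,M)\mapsto(\alpha,\beta,z)$ is an analytic diffeomorphism of $(0,\infty)^3$, with inverse given by
\begin{equation}\label{inverse}
4\pi\varrho=\frac{k^2\beta}{\alpha z^2},\qquad y=\frac{c\alpha z}k,\qquad M=\beta yc^2.
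\end{equation}
A dot will denote the derivative in $\tau=\log y$.

\begin{proposition}
Where $z\neq1$, the profile equations are equivalent to
\begin{equation}\label{DS}
\dot\alpha=\alpha(3-\alpha-\ell),\qquad\dot\beta=\beta\big(\alpha-1+(\gamma-1)\ell\big),\qquad\dot z=z\big(\alpha-2+\tfrac{\gamma+1}2\ell\big),
\end{equation}
with
\begin{equation}\label{ell}
\ell=\Pi(\alpha)+\frac{\beta-\Pi(\alpha)}{1-z^2},\qquad\Pi(\alpha)=2+(\gamma-1)\Big(\frac\alpha k+\frac{n\alpha^2}{k^2}\Big).
\end{equation}
\end{proposition}
\begin{proof}
Logarithmic differentiation gives \eqref{DS} and $\dot w/w=\alpha+\ell-2$. Multiplying the second equation of \eqref{profile ode} by $y/c^2$ gives
\[\ell=\beta+z^2\Big((1-2n)\frac\alpha k-n(1-n)\frac{\alpha^2}{k^2}+\alpha+\ell-2\Big)=\beta+z^2(\ell-\Pi(\alpha)),\]
which is \eqref{ell}.
\end{proof}

On the invariant plane $z=0$ we have $\ell=\beta$, the equation of hydrostatic balance. There \eqref{DS} is the planar system of \cite{Lam} in other coordinates. The singular star \eqref{singular} is the invariant line
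\[\alpha=\alpha_\infty:=k/n,\qquad\beta=\beta_\infty:=2/n,\]
on which $\ell=\Pi=2/n$ and $\dot z=z/n$. We write $\mb d=(\alpha-\alpha_\infty,\beta-\beta_\infty)$ and $\mb Y=(\alpha,\beta,z^2)$.

\subsection{Steady states of the dynamical system}

The centre of the star corresponds to the steady state $\mb Y=(3,0,0)$.

\begin{lemma}\label{centre}
For each $\varrho_0>0$ there is a unique solution regular at $y=0$ with $\varrho(0)=\varrho_0$, and for it $\varrho$ and $U/y$ are analytic in $y^2$. Near the centre
\[\mb Y=\Xi(R^2,\epsilon R^2),\qquad R^2=\frac{4\pi}{3\gamma}\varrho_0^ny^2,\qquad\epsilon=\frac{k^2}{12\pi\varrho_0},\]
where $\Xi$ is analytic and independent of $\varrho_0$. The value $\epsilon=0$ gives the gaseous Lane--Emden star.
\end{lemma}
\begin{proof}
A regular solution has $\alpha\to3$, $\beta\sim R^2$ and $z^2\sim\epsilon R^2$ as $y\to0$. In the variables $\mb Y$ the system is analytic at $(3,0,0)$, with eigenvalues $-3,2,2$. Its unstable manifold is an analytic graph over $(\beta,z^2)$, on which the linear part of the system is twice the identity. By Poincar\'e's theorem the flow on this manifold is linearised by an analytic map tangent to the identity. This gives $\Xi$, and the orbits are the images of rays. By \eqref{inverse}, the ray of slope $\epsilon>0$ is a solution with the stated properties. The ray of slope $0$ lies in the plane $z=0$.
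\end{proof}

We use one result on static stars, the tail estimate of \cite[Section 2.5]{Lam}; see also \cite{Chandra}. In three dimensions it implies the following. \emph{If $1\le\gamma<6/5$, the gaseous Lane--Emden star has infinite extent, and the ratios of its density and mass function to those of \eqref{singular} tend to $1$ at infinity.} Thus $\mb d\to0$ along the orbit $\epsilon=0$. The linearisation of the planar system at $\mb d=0$ is
\[B=\begin{pmatrix}-\alpha_\infty&-\alpha_\infty\\\beta_\infty&(\gamma-1)\beta_\infty\end{pmatrix},\qquad\text{with eigenvalues}\quad-\frac{6-5\gamma}{2n}\pm\frac{i\nu}n,\]
because
\begin{equation}\label{nu}
\nu^2=2kn-\tfrac14(6-5\gamma)^2.
\end{equation}
Note that $\nu>4/5$. We define $|\mb d|$ and $\arg\mb d$ in linear coordinates in which $B$ is multiplication by the eigenvalue with positive imaginary part.

To study sonic points we multiply the vector field \eqref{DS} by $1-z^2$ and call the new time $\varsigma$. The resulting polynomial field vanishes on the curve $\mathcal C=\{z=1,\ \beta=\Pi(\alpha)\}$, which contains $P_\infty=(\alpha_\infty,\beta_\infty,1)$.

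\begin{lemma}\label{sonic}
Through each $P\in\mathcal C$ near $P_\infty$ there passes an invariant curve $\mathcal S_P$, which contains every orbit converging to $P$ faster than $e^{-\varsigma/n}$. On $\mathcal S_P$ the quantities $\alpha,\beta,\ell$ are holomorphic functions of $z$ in a fixed disc $\mathbb D$ centred at $1$, and depend analytically on $P$. The curve $\mathcal S_{P_\infty}$ is the line $\mb d=0$.
\end{lemma}
\begin{proof}
The field has the form $(1-z^2)\mb F_0+(\beta-\Pi)\mb F_1$, where $\mb F_1=(-\alpha,(\gamma-1)\beta,\frac{\gamma+1}2z)$ and $\mb F_0(P_\infty)=(0,0,1/n)$. Its linearisation at $P_\infty$ maps into the span of $\mb F_0$ and $\mb F_1$, and is triangular there. Hence the eigenvalues are
\[0,\qquad-2/n,\qquad(\gamma-1)\beta_\infty+\alpha_\infty\Pi'(\alpha_\infty)\ge0.\]
For $P$ near $P_\infty$ there is therefore a simple eigenvalue near $-2/n$, and the others have real part greater than $-1/(2n)$. Let $\mathcal S_P$ be the associated strong stable manifold. It consists of the orbits with the stated rate of convergence, is analytic, and depends analytically on $P$; see \cite{CFL} for the analyticity. For $P=P_\infty$ it is the line $\mb d=0$, so for nearby $P$ it is a graph over a fixed disc in $z$. Since $\beta-\Pi$ vanishes at $z=1$, the claim for $\ell$ follows from \eqref{ell}.
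\end{proof}

\subsection{Behaviour for large central density}

In this subsection $\gamma<6/5$. By Lemma \ref{centre} and continuous dependence, as $\varrho_0\to\infty$ the regular solution $\mb Y$ converges to the Lane--Emden orbit, uniformly for $R$ in bounded sets. We now follow it further out.

\begin{proposition}\label{tail}
Let $\theta>0$ and $z_1\in(0,1)$. There is $R_1$ such that the following holds for all large $\varrho_0$. Starting from $R=R_1$, the function $z$ increases until it reaches $z_1$, and $|\mb d|\le\theta$ on this arc. The increase of $\arg\mb d$ along the arc tends to infinity with $\varrho_0$.
\end{proposition}
\begin{proof}
The line $\mb d=0$ is invariant. So for $z\le z_1$ and small $\mb d$,
\[\dot{\mb d}=\big(B+O(|\mb d|+z^2)\big)\mb d,\qquad\dot z/z=1/n+O(|\mb d|).\]
Let $\tau_1$ correspond to $R_1$, and put $b=(6-5\gamma)/(4n)$. As long as $|\mb d|$ stays below a small constant, we have $\dot z/z\ge1/(2n)$, hence $\int z^2d\tau\le n$, and hence
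\[|\mb d(\tau)|\le C|\mb d(\tau_1)|e^{-b(\tau-\tau_1)}.\]
By the tail estimate, $|\mb d(\tau_1)|$ is as small as we wish if first $R_1$ and then $\varrho_0$ are large. A continuity argument proves the first claim. The same bounds give $\arg\mb d(\tau)-\arg\mb d(\tau_1)=\nu(\tau-\tau_1)/n+O(1)$. The duration of the arc tends to infinity because $z(\tau_1)\to0$.
\end{proof}

Since $\theta$ is arbitrary, $\mb d\to0$ on this arc, uniformly for $z$ in compact subsets of $(0,1)$.

\begin{lemma}\label{Hunter sonic}
Along a Hunter sequence the sonic point $P$ tends to $P_\infty$, and eventually the orbit reaches $P$ along $\mathcal S_P$. For $z_1\in\mathbb D\cap(0,1)$, the end point of the arc in Proposition \ref{tail} eventually lies on this final piece.
\end{lemma}
\begin{proof}
As $\ell$ is finite at $y_*$, we have $P\in\mathcal C$. At $y_*$, Definition \ref{def Hunter} gives $\alpha=ky/c\to\alpha_\infty$ and $\ell\to2/n$, so $\dot z(y_*)\to1/n$. Since $\frac d{d\varsigma}(1-z)=-(1+z)\dot z\,(1-z)$, the orbit converges to $P$ with exponential rate $2\dot z(y_*)>1/n$. It therefore lies on $\mathcal S_P$.

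On both arcs $\mb d\to0$. By \eqref{inverse}, on both of them $y$ converges to the same strictly increasing function of $z$. So the value of $y$ at the end of the first arc is among those covered by the final piece.
\end{proof}

\section{Linear stability for radial perturbations}

\subsection{The linearised equation in Lagrangian coordinates}

We label each shell of gas by the mass $m$ it encloses and write $r(t,m)$ for its radius. Then $\rho=(4\pi r^2\partial_mr)^{-1}$, and the Euler--Poisson system is the single equation
\begin{equation}\label{Lag}
\partial_t^2r=-4\pi r^2\partial_mp-m/r^2.
\end{equation}
We perturb $r$ to $r(1+\zeta)$ and regard $\zeta$ as a function of $t$ and the unperturbed radius. To first order the Eulerian perturbation is
\begin{equation}\label{EL}
\delta\rho=-r^{-2}\partial_r(r^3\rho\zeta),\qquad\delta u=rD_t\zeta+(u-r\partial_ru)\zeta.
\end{equation}
Conversely, a smooth radial $\delta\rho$ determines a unique smooth radial $\zeta$ through the first formula. The second formula is then the linearised continuity equation, integrated from the centre. So the two linearisations are equivalent, and modes correspond to $\zeta=(-t)^{-\lambda}\chi(y)$ with $\chi$ smooth on the ball $y\le y_*$. Let
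\[\lambda_0=\frac{7-5\gamma}2,\qquad\sigma=\lambda-\lambda_0,\qquad\bar\sigma=1-\lambda_0=\frac52(\gamma-1)\ge0,\qquad h=\varrho y^4.\]

\begin{proposition}[Mode equation]
The function $\zeta=(-t)^{-\lambda}\chi(y)$ solves the linearisation of \eqref{Lag} if and only if
\begin{equation}\label{mode}
\big(h(c^2-w^2)\chi'\big)'-2\sigma hw\chi'-\big(\sigma(hw)'+\sigma^2h\big)\chi+V\chi=0,
\end{equation}
where $V=\lambda_0^2h-\lambda_0(hw)'+hc^2y^{-2}\big(3\beta-(3\gamma-1)\ell\big)$. For $\sigma=\bar\sigma$ a solution is $\chi=U/y$.
\end{proposition}
\begin{proof}
The pressure of a shell changes by $-\gamma p(3\zeta+r\partial_r\zeta)$. Hence
\[D_t^2(r\zeta)=\frac1\rho\partial_r\big(\gamma p(3\zeta+r\partial_r\zeta)\big)-2\zeta\frac{\partial_rp}\rho+2\zeta\frac m{r^2}.\]
The left side equals $r^{-1}D_t(r^2D_t\zeta)+\zeta D_tu$, and $D_tu=-\partial_rp/\rho-m/r^2$. Therefore
\[\rho r^2D_t(r^2D_t\zeta)=\partial_r(\gamma pr^4\partial_r\zeta)+r^3\Big((3\gamma-1)\partial_rp+3\rho\frac m{r^2}\Big)\zeta.\]
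With $s=-\log(-t)$ we have $D_t=e^s(\partial_s+w\partial_y)$, and this becomes
\[\varrho y^2(\lambda+1-2n+w\partial_y)\big[y^2(\lambda\chi+w\chi')\big]=(hc^2\chi')'+hc^2y^{-2}\big(3\beta-(3\gamma-1)\ell\big)\chi.\]
Since $(\varrho y^2w)'=k\varrho y^2$ and $2n+k-1=2\lambda_0$, the left side is
\[(\lambda-2\lambda_0)h(\lambda\chi+w\chi')+\big(hw(\lambda\chi+w\chi')\big)'.\]
Collecting terms gives \eqref{mode}. Finally, differentiating \eqref{Lag} in $t$ shows that $\zeta=u/r=(-t)^{-1}U/y$ is a solution.
\end{proof}

The points $0$ and $y_*$ are regular singular points of \eqref{mode}, with exponents $\{0,-3\}$ and $\{0,-\sigma/\kappa\}$. A solution that is smooth at such a point is analytic there, because its Taylor series converges and no non-zero solution vanishes to infinite order. The solution regular at $0$ is unique up to multiples, is even, and has $\chi(0)\ne0$.

\subsection{The eigenvalue problem as a Schr\"odinger equation}

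For $0<y<y_*$ define
\[x=\int_0^y\frac{c}{c^2-w^2},\qquad H=(hc)^{1/2},\qquad\varphi=H\exp\Big(-\sigma\int_0^y\frac w{c^2-w^2}\Big)\chi.\]
The variable $x$ ranges over $(0,\infty)$. The function $x+\frac1{2\kappa}\log(y_*-y)$ is analytic at $y_*$, so $q=e^{-2\kappa x}$ is an analytic local coordinate there. From now on, primes on functions of $x$ denote $x$-derivatives.

\begin{proposition}\label{reduction}
Equation \eqref{mode} is equivalent to
\begin{equation}\label{Sch}
-\varphi''+W\varphi=-\sigma^2\varphi,\qquad W=\frac{c^2}{y^2}(1-z^2)\mathcal W,
\end{equation}
where, with $\eta=2-\frac{\gamma+1}4\ell$,
\begin{equation}\label{calW}
\mathcal W=\frac d{d\tau}\big[(1-z^2)\eta\big]+(1-z^2)\eta\Big(\eta-1-\frac{\gamma-1}2\ell\Big)-3\beta+(3\gamma-1)\ell-\frac{z^2\alpha^2}{k^2}\lambda_0\Big(\lambda_0-k-\frac{2k}\alpha\Big).
\end{equation}
The potential $W$ is real and independent of $\sigma$. It satisfies $W=2x^{-2}+O(1)$ as $x\to0$, and it has a convergent expansion $W=\sum_{l\ge1}b_lq^l$ for large $x$. Moreover, $\lambda$ is an eigenvalue if and only if \eqref{Sch} has a non-zero solution which is
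\begin{enumerate}
\item \emph{regular}, meaning that $\varphi=O(x^2)$ as $x\to0$, and
\item \emph{outgoing}, meaning that $e^{\sigma x}\varphi$ is analytic in $q$ at $q=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Substitute $\chi=\exp(\sigma\int_0^y\frac w{c^2-w^2})\psi$ in \eqref{mode}. All terms linear in $\sigma$ cancel, leaving
\[\partial_y\big(h(c^2-w^2)\partial_y\psi\big)+V\psi=\sigma^2\frac{h}{1-z^2}\psi.\]
This is $H^{-2}\partial_x(H^2\partial_x\psi)+(1-z^2)h^{-1}V\psi=\sigma^2\psi$. So $\varphi=H\psi$ solves \eqref{Sch} with $W=H''/H-(1-z^2)V/h$. Formula \eqref{calW} follows from
\[\partial_x=\frac cy(1-z^2)\partial_\tau,\qquad\frac{\dot H}H=\eta,\qquad\partial_\tau\log\frac cy=-1-\frac{\gamma-1}2\ell,\qquad\frac{\partial_y(hw)}h=k+\frac{2k}\alpha,\]
together with $y/c=z\alpha/k$. At the centre $\mathcal W=2+O(y^2)$ and $xc/y=1+O(y^2)$. At $y_*$ the function $\mathcal W$ is analytic and $1-z^2$ vanishes. This gives the two expansions. For the last claim, note that $e^{\sigma x}\varphi=H\exp(\sigma\int_0^y\frac1{c+w})\chi$. The factor multiplying $\chi$ is analytic and non-zero at $y_*$, and is of order $x^2$ at $0$.
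\end{proof}

Outgoing solutions have the form
\begin{equation}\label{Jost}
J(x,\sigma)=e^{-\sigma x}\sum_{l\ge0}a_lq^l,\qquad4\kappa l(\kappa l+\sigma)a_l=\sum_{i=1}^lb_ia_{l-i}.
\end{equation}
For $\Re\sigma>-\kappa$ there is exactly one up to multiples, and it has $a_0\ne0$.

Write $[\varphi,\psi]=\varphi\psi'-\varphi'\psi$. If $\varphi$ and $\tilde\varphi$ are regular solutions with parameters $\sigma$ and $\tilde\sigma$, then
\begin{equation}\label{Green}
[\varphi,\tilde\varphi](x)=(\tilde\sigma^2-\sigma^2)\int_0^x\varphi\tilde\varphi,\qquad\Im(\overline\varphi\varphi')(x)=\Im(\sigma^2)\int_0^x|\varphi|^2.
\end{equation}

\subsection{The potential for large central density}

In this subsection $\gamma<6/5$. By \eqref{DS}, $\mathcal W$ is a smooth function of $\mb Y$ on $\{z<1\}$. On the line $\mb d=0$ we have $\eta=\lambda_0/n$, and the terms in $z^2$ in \eqref{calW} cancel. By \eqref{nu}, what remains is
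\[n^2\mathcal W=\lambda_0(\lambda_0-1)-2kn=-\tfrac14-\nu^2.\]
On any orbit,
\begin{equation}\label{dxdz}
\frac{dx}{dz}=\frac\alpha{k(1-z^2)(\alpha-2+\frac{\gamma+1}2\ell)}.
\end{equation}
For the singular star this gives $z=\tanh x$, and so its potential is
\[W_\infty=-\frac{\frac14+\nu^2}{\sinh^2x}.\]
The coefficient exceeds the Hardy constant $\frac14$. This is the source of the instability.

\begin{proposition}\label{potential}
Let $x_c=\varrho(0)^{-1/2}$. Given $\theta>0$, there is $A>1$ such that all profiles with $\varrho(0)$ large satisfy
\begin{enumerate}
\item $|x^2W-2|\le\theta$ for $x\le x_c/A$;
\item $|x^2W+\frac14+\nu^2|\le\theta$ for $Ax_c\le x\le1/A$;
\item $|x^2W|\le C$ for $x\le1$.
\end{enumerate}
Moreover $W\to W_\infty$ locally uniformly on $(0,\infty)$ as $\varrho(0)\to\infty$. Along a Hunter sequence we also have $\kappa\to1$, and $W$, as a function of $q$, is holomorphic on a fixed disc about $0$ and converges there to $-(1+4\nu^2)q/(1-q)^2$.
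\end{proposition}
\begin{proof}
Fix $z_1\in(\tanh1,1)$ and consider the orbit up to the end of the arc in Proposition \ref{tail}. There $\mb Y$ stays in a fixed compact subset of $\{\alpha>0,\ z<1\}$, and $\ell\ge-o(1)$. The function $g=xc/y$ tends to $1$ at the centre, and
\[\dot g=\frac1{1-z^2}-\Big(1+\frac{\gamma-1}2\ell\Big)g,\qquad x^2W=g^2(1-z^2)\mathcal W(\mb Y).\]
So $g$ is bounded above and below. Hence $x^2W$ is bounded and $x$ is comparable to $z$. For $R$ in a bounded set, $x$ is comparable to $x_cR$.

If $x\le x_c/A$ with $A$ large, then $R$ is small, so $\mb Y$ is near $(3,0,0)$ and $g$ is near $1$. This proves i. Next let $\theta'$ be small, and choose $R_1$ so that $|\mb d|\le\theta'$ for $R\ge R_1$. The equation for $g$ gives an $R_2$, independent of $\varrho(0)$, such that $|g-n|\le C\theta'$ when $R\ge R_2$ and $z\le\theta'$. For large $A$ this range contains $Ax_c\le x\le1/A$, which proves ii.

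From \eqref{dxdz}, the convergence $\mb d\to0$ and the bound $x\le Cz$, we get $x\to\artanh z$ locally uniformly on $(0,z_1]$. This proves iii. It also proves $W\to W_\infty$, since $z_1$ may be taken close to $1$.

Along a Hunter sequence, Lemmas \ref{sonic} and \ref{Hunter sonic} show that $W$ and $(1-z)\,dx/dz$ are holomorphic in $z\in\mathbb D$ and converge locally uniformly to their values for the singular star. The residue of $dx/dz$ at $z=1$ is $-1/(2\kappa)$, so $\kappa\to1$. By Lemma \ref{Hunter sonic} and the previous paragraph, $x\to\artanh z$ at the real points $z<1$ of $\mathbb D$. Hence $q\to(1-z)/(1+z)$ locally uniformly on $\mathbb D$. Inverting this map near $z=1$ proves the last claim.
\end{proof}

The next lemma says that regular solutions cannot concentrate in the core.

\begin{lemma}\label{core}
For each $K\ge1$ there is $C_K$ with the following property. If $\varrho(0)$ is large, $x_1\le1$ and $|\sigma|x_1\le K$, then every regular solution of \eqref{Sch} satisfies
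\[\sup_{(0,x_1]}|\varphi|\le C_K\big(|\varphi(x_1)|+x_1|\varphi'(x_1)|\big).\]
\end{lemma}
\begin{proof}
Take $\theta=\frac14$ in Proposition \ref{potential} and let $x_0=\min\{x_c/A,\,1/(2|\sigma|),\,x_1\}$. On $(0,x_0]$ we have $\Re(W+\sigma^2)>0$. So $|\varphi|^2$ is convex there, and since it vanishes at $0$ it is increasing. It remains to treat $[x_0,x_1]$.

Write $\varphi=x^{1/2}f(\log x)$, so that $f''=(\frac14+x^2W+x^2\sigma^2)f$, and let $E=(\nu^2|f|^2+|f'|^2)^{1/2}$. The derivative of $\log E$ in $\log x$ is at most $|\frac14+\nu^2+x^2W+x^2\sigma^2|/(2\nu)$ in modulus. On $[x_0,x_1]$ this is bounded in terms of $K$. It is at most $1/(4\nu)<1/2$ outside the intervals
\[[x_c/A,\,Ax_c],\qquad[1/A,\,1],\qquad[1/(2|\sigma|),\,K/|\sigma|],\]
whose total length in $\log x$ is $3\log A+\log2K$. Therefore $x^{1/2}E$ is bounded on $[x_0,x_1]$ by $C_K$ times its value at $x_1$.
\end{proof}

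\subsection{(In)stability results}

We prove parts i, ii and iii of Theorem \ref{main} as three separate theorems. Let $\mathcal H=-\partial_x^2+W$ on $L^2(0,\infty)$. By Proposition \ref{reduction} this operator is bounded below and in the limit point case at both ends, so it has a unique self-adjoint realisation. Its essential spectrum is $[0,\infty)$. We use the oscillation theorem in the following form \cite{GST,Weidmann}. \emph{For real $E$, the spectral subspace of $\mathcal H$ for $(-\infty,E)$ has dimension equal to the number of zeros in $(0,\infty)$ of the solution of $-\varphi''+W\varphi=E\varphi$ that is square integrable at $0$.}

\begin{theorem}\label{count}
For any profile, every eigenvalue with $\Re\lambda\ge\lambda_0$ is real and has one mode up to multiples. Exactly $N$ eigenvalues are greater than $1$.
\end{theorem}
\begin{proof}
Modes are unique up to multiples because the regular solution is. Let $\Re\sigma>0$. Solutions of \eqref{Sch} behave like $x^2$ or $x^{-1}$ at $0$, and like $e^{-\sigma x}$ or $e^{\sigma x}$ at infinity. So a solution is regular and outgoing if and only if it lies in $L^2$. Thus $\lambda$ is an eigenvalue if and only if $-\sigma^2$ is an eigenvalue of $\mathcal H$, and this forces $\sigma$ to be real.

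If $\sigma\ne0$ is imaginary, then $\Im(\overline JJ')=-|a_0|^2\Im\sigma\ne0$. By \eqref{Green}, $J$ is not regular.

Since $\bar\sigma\ge0$, the eigenvalues $\lambda>1$ correspond one to one to the eigenvalues of $\mathcal H$ below $-\bar\sigma^2$. The regular solution for $E=-\bar\sigma^2$ is a positive function times $U/y$, so it has $N$ zeros. The oscillation theorem finishes the proof.
\end{proof}

\begin{theorem}\label{large}
Let $\gamma<6/5$. As $\varrho(0)\to\infty$ we have $N\ge(1-o(1))\frac\nu{2\pi}\log\varrho(0)$, and the largest eigenvalue is at least a constant times $\varrho(0)^{1/2}$.
\end{theorem}
\begin{proof}
Let $0<\theta<\nu^2/2$ and $\tilde\nu=(\nu^2-2\theta)^{1/2}$. Take $A$ as in Proposition \ref{potential}, increased so that $\theta A^2>\bar\sigma^2$. On an interval $[a,ae^{\pi/\tilde\nu}]\subset[Ax_c,1/A]$ let
\[\varphi_a=x^{1/2}\sin\big(\tilde\nu\log(x/a)\big),\]
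and extend it by zero. Then $\int(\varphi_a')^2=(\frac14+\tilde\nu^2)\int\varphi_a^2/x^2$, so that
\[\int\big((\varphi_a')^2+W\varphi_a^2\big)\le-\theta\int\frac{\varphi_a^2}{x^2}<-\bar\sigma^2\int\varphi_a^2.\]
There are at least $\frac{\tilde\nu}\pi\log\frac1{A^2x_c}-1$ such intervals with disjoint interiors. By the min-max principle and the proof of Theorem \ref{count}, $N$ is at least this number. As $\theta$ is arbitrary, the first claim follows. The choice $a=Ax_c$, with $\theta$ fixed, shows that the lowest eigenvalue of $\mathcal H$ is at most $-\theta A^{-2}e^{-2\pi/\tilde\nu}\varrho(0)$. This is the second claim.
\end{proof}

To reach the rest of the half plane $\Re\lambda\ge0$, we solve the limiting problem explicitly. From here on we normalise \eqref{Jost} by $a_0=\kappa+\sigma$ and $a_1=b_1/(4\kappa)$. Then $J$ is holomorphic in $\sigma$ for $\Re\sigma>-2\kappa$. If $b_1\ne0$ it spans the outgoing solutions in that half plane, since at $\sigma=-\kappa$ the recursion forces $a_0=0$.

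\begin{lemma}\label{limit problem}
Let $J_\infty$ be the outgoing solution for $W_\infty$. For $\Re\sigma,\Re\tilde\sigma>-2$ the limit
\[D(\sigma,\tilde\sigma)=\lim_{x\to0}\frac{[J_\infty(\cdot,\sigma),J_\infty(\cdot,\tilde\sigma)](x)}{\sigma-\tilde\sigma}\]
exists, where the quotient is extended holomorphically to $\sigma=\tilde\sigma$. For real $\sigma$ we have $D(\sigma,\sigma)\ne0$. The zeros of $D(\cdot,\bar\sigma)$ in $\Re\sigma\ge-\lambda_0$ are exactly the points $\Lambda_l-\lambda_0$, $l\ge1$, and they are simple.
\end{lemma}
\begin{proof}
In the variable $\coth x$, equation \eqref{Sch} with potential $W_\infty$ is Legendre's equation of degree $-\frac12+i\nu$ and order $\sigma$. Hence
\[J_\infty=(1+\sigma)e^{-\sigma x}\,{}_2F_1\Big(\tfrac12+i\nu,\tfrac12-i\nu;1+\sigma;\tfrac12(1-\coth x)\Big).\]
Let $G_\pm(\sigma)=1/\Gamma(\frac12+\sigma\pm i\nu)$ and $C_0=\Gamma(-2i\nu)/\Gamma(\frac12-i\nu)$. The connection formula for ${}_2F_1$ at infinity gives
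\[J_\infty=\Gamma(2+\sigma)\Big(C_0G_-(\sigma)(2x)^{\frac12+i\nu}+\overline{C_0}G_+(\sigma)(2x)^{\frac12-i\nu}\Big)+O(x^{3/2})\qquad\text{as }x\to0.\]
This holds locally uniformly in $\sigma$ and may be differentiated in $x$. So $D$ exists, and up to a factor without zeros it equals
\[\frac{G_+(\sigma)G_-(\tilde\sigma)-G_-(\sigma)G_+(\tilde\sigma)}{\sigma-\tilde\sigma}.\]
If $D(\sigma,\bar\sigma)=0$, then $|G_+(\sigma)|=|G_-(\sigma)|$. When $\Im\sigma>0$ we have $|l+\frac12+\sigma+i\nu|>|l+\frac12+\sigma-i\nu|$ for all $l\ge0$, so the Weierstrass product for $1/\Gamma$ gives $|G_+|>|G_-|$. When $\Im\sigma<0$ the opposite inequality holds. Thus all zeros of $D(\cdot,\bar\sigma)$ are real.

For real $\sigma=\lambda-\lambda_0$ and $\tilde\sigma=\tilde\lambda-\lambda_0$, the function $D$ is a smooth non-vanishing multiple of
\[\frac{\sin(\vartheta(\lambda)-\vartheta(\tilde\lambda))}{\lambda-\tilde\lambda}.\]
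Now $\vartheta'(\lambda)=\sum_{l\ge0}\nu\,|l+\frac12+\sigma+i\nu|^{-2}>0$. Also, by the functional equation of $\Gamma$,
\[\vartheta(1)-\vartheta(0)=\arg\big(\tfrac52\gamma-3+i\nu\big)<\pi.\]
These two facts give all the claims.
\end{proof}

\begin{theorem}\label{exact}
Consider a Hunter sequence, indexed by $j$. For large $j$ there is no eigenvalue with $0\le\Re\lambda<1$. For each $l$, the $l$th smallest eigenvalue in $(1,\infty)$ tends to $\Lambda_l$.
\end{theorem}
\begin{proof}
By Proposition \ref{potential} we have $\kappa\to1$ and $b_1\to-(1+4\nu^2)\neq0$, and the coefficients of $W$ obey $|b_l|\le CQ^l$ with $C,Q$ independent of $j$. The series \eqref{Jost} for large $x$, followed by continuous dependence, shows that $J_j\to J_\infty$ in $C^1_{\rm loc}(0,\infty)$, locally uniformly in $\Re\sigma>-\frac32$. Recall that $\lambda_0\le1$. In this proof we call $\sigma$ an eigenvalue when $\sigma+\lambda_0$ is one.

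\textbf{Step 1: the eigenvalues with $-1\le\Re\sigma\le0$ are bounded uniformly for large $j$.}

Let $\sigma$ be such an eigenvalue with $|\sigma|$ large, and let $\varphi=J_j/a_0$. Since $|\kappa l+\sigma|\ge|\Im\sigma|$, induction in \eqref{Jost} gives $|a_l/a_0|\le C(2Q)^l/|\sigma|$ for $l\ge1$. Define
\[f_\pm=\tfrac12e^{\pm\sigma x}(\varphi\mp\varphi'/\sigma),\qquad\text{so that}\qquad\varphi=f_+e^{-\sigma x}+f_-e^{\sigma x},\qquad f_\pm'=\mp\frac{e^{\pm\sigma x}W\varphi}{2\sigma}.\]
At a fixed large $X$ we then have $(f_+,f_-)=(1,0)+O(1/|\sigma|)$. On $(0,X]$ the exponentials are bounded and $|W|\le C/x^2$. Let $1\le K\le|\sigma|$ and $x_1=K/|\sigma|$. Since $\int_{x_1}^X|W|/|\sigma|\le C/K$, Gr\"onwall's inequality gives $(f_+,f_-)(x_1)=(1,0)+O(1/K)$. Hence
\[(\overline\varphi\varphi')(x_1)=-\sigma|e^{-\sigma x_1}|^2\big(1+O(1/K)\big).\]
Fix $K$ large. Then $|\Im(\overline\varphi\varphi')(x_1)|\ge|\sigma|/2$ for large $|\sigma|$. On the other hand $\varphi$ is regular, so Lemma \ref{core} bounds $|\varphi|$ on $(0,x_1]$ by a constant $C_K'$. Since $|\Im\sigma^2|\le2|\sigma|$, identity \eqref{Green} gives $|\Im(\overline\varphi\varphi')(x_1)|\le2K(C_K')^2$. So $|\sigma|$ is bounded.

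\textbf{Step 2: limits of eigenvalues are zeros of $D$.}

Suppose that along a subsequence $\sigma_j\ne\tilde\sigma_j$ are eigenvalues with real part at least $-1$, and that they converge to $\sigma$ and $\tilde\sigma$. The solutions $J_j(\cdot,\sigma_j)$ and $J_j(\cdot,\tilde\sigma_j)$ are regular, and their Cauchy data at $x=1$ are bounded. By Lemma \ref{core} they are uniformly bounded on $(0,1]$. So \eqref{Green} gives
\[\left|\frac{[J_j(\cdot,\sigma_j),J_j(\cdot,\tilde\sigma_j)](x)}{\sigma_j-\tilde\sigma_j}\right|\le Cx\qquad\text{for }x\le1.\]
For fixed $x$ the quotient is holomorphic in the two parameters and converges locally uniformly. Letting $j\to\infty$ and then $x\to0$, we obtain $D(\sigma,\tilde\sigma)=0$.

By Step 1 and Theorem \ref{count}, the eigenvalues with $-\lambda_0\le\Re\sigma\le S$ are uniformly bounded for any fixed $S$. Take $\tilde\sigma_j=\bar\sigma$ above. Lemma \ref{limit problem} shows that those different from $\bar\sigma$ can accumulate only at the points $\Lambda_l-\lambda_0$, all of which exceed $\bar\sigma$. This proves the first claim of the theorem. Since $D$ does not vanish on the real diagonal, two distinct eigenvalues cannot approach the same point $\Lambda_l-\lambda_0$.

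\textbf{Step 3: each $\Lambda_l-\lambda_0$ is a limit of eigenvalues.}

Let $\sigma$ range over a compact real interval around this point. Let $\varphi_j(\cdot,\sigma)$ be the regular solution that is positive near $0$ and has $\varphi_j^2+(\varphi_j')^2=1$ at $x=1$. As in Step 2, $[\varphi_j(\cdot,\sigma),J_j(\cdot,\bar\sigma)](x)=O(x)$ uniformly. So any limit of these solutions solves the limiting equation, and its Wronskian with $J_\infty(\cdot,\bar\sigma)$ tends to $0$ as $x\to0$.

The limiting equation has a basis $x^{\frac12\pm i\nu}(1+O(x^2))$. The limit is therefore $\pm\varphi_\infty(\cdot,\sigma)$, where $\varphi_\infty$ is the normalised solution whose leading term at $0$ is a positive multiple of that of $J_\infty(\cdot,\bar\sigma)$. This applies along any convergent sequence of parameters. Hence the distance from the Cauchy data of $\varphi_j$ at $x=1$ to those of $\pm\varphi_\infty$ tends to $0$ uniformly in $\sigma$. By continuity, the sign does not depend on $\sigma$ once $j$ is large.

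The constant $[J_\infty(\cdot,\sigma),\varphi_\infty(\cdot,\sigma)]$ is a positive multiple of $(\sigma-\bar\sigma)D(\sigma,\bar\sigma)$, so it changes sign at $\Lambda_l-\lambda_0$. It follows that $[J_j(\cdot,\sigma),\varphi_j(\cdot,\sigma)]$ has a zero converging to that point. This zero is an eigenvalue.
\end{proof}

\section{Nonlinear instability}

The quantity $\rho/(\nabla\cdot\mb u)^2$ at $\mb x=0$ is invariant under scaling. For the solution \eqref{ansatz}, and for all its time translates, it equals $\varrho(0)/4$ at every time. So a change in this quantity cannot be undone by a symmetry.

\begin{theorem}\label{nonlinear}
Consider a profile with $N\ge1$. There is $\theta_0>0$ such that for every small $\delta>0$ there are $t_\delta\in(-1,0)$ and a smooth radial solution of \eqref{EP1}--\eqref{EP2} on $\{-1\le t\le t_\delta,\ r\le y_1(-t)^n\}$ with the following properties. Its data at $t=-1$ converge to the profile in $C^\infty$ as $\delta\to0$, and
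\[\Big|\frac\rho{(\nabla\cdot\mb u)^2}(t_\delta,0)-\frac{\varrho(0)}4\Big|\ge\theta_0.\]
\end{theorem}
\begin{proof}
On the ball $\mathcal B=\{|\mb y|\le y_1\}$ we use $s=-\log(-t)$ and the unknown $Z=(a,\mb v)$, where $a=\log(t^2\rho)$ and $\mb v=(-t)^{1-n}\mb u$. For radial solutions the system is
\begin{align*}
\partial_sa+(\mb v+n\mb y)\cdot\nabla a+\nabla\cdot\mb v+2&=0,\\
\partial_s\mb v+(\mb v+n\mb y)\cdot\nabla\mb v+\gamma e^{(\gamma-1)a}\nabla a+(1-n)\mb v+4\pi\mb y\int_0^1b^2e^{a(b\mb y)}db&=0.
\end{align*}
The profile is a steady state $\bar Z$. The system is symmetrisable hyperbolic, and $f\mapsto\int_0^1b^2f(b\,\cdot)\,db$ is bounded on every $H^l(\mathcal B)$. Since $w>c$ at $y_1$, all characteristics leave $\mathcal B$ when $Z$ is near $\bar Z$. So no boundary condition is needed, and the boundary terms in the energy estimates have a favourable sign. The usual energy method \cite{Majda} gives a smooth solution for as long as $Z-\bar Z$ stays small in $H^3(\mathcal B)$.

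\textbf{Step 1: the resolvent.} Let $\mathcal L$ be the linearised operator, $\lambda>1$ its largest real eigenvalue, and $Z_1$ the mode with $\chi(0)=1$, continued analytically to $\mathcal B$. We claim that for real $\mu>\lambda$ the operator $\mu-\mathcal L$ is onto the space of analytic radial fields on $\mathcal B$.

Write the first components of the unknown and of the right side as $-\partial_y(y^3\varrho\chi)/(y^2\varrho)$ and $-\partial_y(y^3\varrho f_1)/(y^2\varrho)$. As in \eqref{EL}, the first equation is then equivalent to the radial velocity perturbation being
\[y\big(\mu\chi+w\partial_y\chi+(U/y-\partial_yU)\chi-f_1\big).\]
The second equation becomes \eqref{mode} with $\sigma=\mu-\lambda_0$ and right side $hf$, where $f$ is analytic and even. The non-zero exponents $-3$ and $-\sigma/\kappa$ are negative. So power series give an even analytic solution near $0$ and an analytic solution near $y_*$. On $(0,y_*)$ their difference solves the homogeneous equation. As $\mu$ is not an eigenvalue, this difference is the sum of a homogeneous solution analytic at $0$ and one analytic at $y_*$. Subtracting these gives a solution analytic on $[0,y_1]$.

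\textbf{Step 2: an approximate solution.} Let $\theta(s)=\delta e^{\lambda s}$ and $Z^{\rm app}=\bar Z+\sum_{i=1}^I\theta^iZ_i$. Matching powers of $\theta$ gives equations $(i\lambda-\mathcal L)Z_i=F_i$ for $i\ge2$, where $F_i$ is an analytic radial field determined by $Z_1,\dots,Z_{i-1}$. We solve them by Step 1. Then $Z^{\rm app}$ satisfies the system up to an error $O(\theta^{I+1})$ in $H^3$.

\textbf{Step 3: the true solution.} Let $Z$ be the solution with $Z(0)=Z^{\rm app}(0)$, and let $\mathcal E$ be the symmetrised energy norm of $Z-Z^{\rm app}$, which is equivalent to its $H^3$ norm. While $\mathcal E$ and $\|Z^{\rm app}-\bar Z\|_{H^4}$ are below a fixed small constant,
\[\frac{d\mathcal E}{ds}\le C\mathcal E+C_I\theta^{I+1},\]
with $C$ independent of $I$. Choose $I$ with $(I+1)\lambda>C$. By Gr\"onwall's inequality and continuity, there is $\theta_1>0$ independent of $\delta$ such that $Z$ exists and $\mathcal E\le C_I'\theta^{I+1}$ for as long as $\theta\le\theta_1$. In particular $Z=\bar Z+\theta Z_1+O(\theta^2)$ in $C^1$.

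By \eqref{EL}, at the centre we have $a=\log\varrho(0)-3\theta+O(\theta^2)$ and $\nabla\cdot\mb v=-2+3\lambda\theta+O(\theta^2)$. Therefore
\[\frac\rho{(\nabla\cdot\mb u)^2}=\frac{e^a}{(\nabla\cdot\mb v)^2}=\frac{\varrho(0)}4\big(1+3(\lambda-1)\theta+O(\theta^2)\big).\]
Since $\lambda>1$, it suffices to take for $t_\delta$ the time at which $\theta$ reaches a fixed small value.
\end{proof}

Theorems \ref{count}, \ref{large}, \ref{exact} and \ref{nonlinear} together prove Theorem \ref{main}.

\appendix

\section{Existence of Hunter sequences}

The existence of Hunter profiles of large central density is due to Sandine \cite{S1,S2}, who constructs them on the whole half line. The form used in this paper follows quickly from Section 2.

\begin{proposition}
For every $\gamma\in[1,6/5)$ there is a Hunter sequence.
\end{proposition}
\begin{proof}
Fix $z_1\in\mathbb D\cap(0,1)$. Let $\mb d(\varrho_0)$ be the point at which the arc of Proposition \ref{tail} meets the plane $z=z_1$. For large $\varrho_0$ it depends continuously on $\varrho_0$, and it is non-zero because the line $\mb d=0$ is invariant. At $R=R_1$ the vector $\mb d$ has a non-zero limit as $\varrho_0\to\infty$. So Proposition \ref{tail} shows that $\mb d(\varrho_0)\to0$, while a continuous choice of $\arg\mb d(\varrho_0)$ tends to infinity.

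As $P$ varies, the curves $\mathcal S_P$ meet the same plane in an analytic arc through $\mb d=0$. This arc is not constant, because different points $P$ give different orbits. Near $0$, one half of it is therefore a graph $\arg\mb d=\omega(|\mb d|)$ with $\omega$ continuous and bounded. By the intermediate value theorem, $\arg\mb d(\varrho_0)-\omega(|\mb d(\varrho_0)|)\in2\pi\mathbb Z$ for a sequence $\varrho_0\to\infty$.

For these values the regular solution lies on some $\mathcal S_P$, and $P\to P_\infty$. On $\mathcal S_P$ the quantity $\dot z/z$ is analytic and close to $1/n$. So the solution crosses $z=1$ analytically and transversally, and it defines a profile. The convergence required in Definition \ref{def Hunter} follows from Lemma \ref{sonic} and \eqref{inverse}.
\end{proof}

\end{document}
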